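# Metastable layers and the inverse cascade in the Kolmogorov flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations with Kolmogorov forcing on a torus of length $L$, at a fixed Reynolds number slightly above $\sqrt2$. Amplitude equations and simulations predict that the flow forms alternating jets, separated by shear layers which persist for exponentially long times and annihilate in pairs. We prove the predicted persistence and annihilation for the Navier–Stokes equations themselves, for all large $L$. Starting near an array of layers in generic position, the narrowest jet, of width $\lambda L$, disappears at a time $\exp((\gamma\lambda+o(1))L)$, and its momentum is redistributed by an explicit rule. This repeats until two layers are left, and the solution then converges to a steady state.

## 1. Introduction

### 1.1. Slow coarsening in forced plane flows

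Two-dimensional flows tend to carry energy supplied at a small scale towards the largest scale available. The basic deterministic model for this *inverse cascade* is the *Kolmogorov flow*
$$u_t+(u\cdot\nabla)u+\nabla\mathsf p=\nu\Delta u+\nu(\sin y,0),\qquad \operatorname{div}u=0,\tag{1.1}$$
where $(x,y)\in\mathbb R/L\mathbb Z\times\mathbb R/2\pi\mathbb Z$. By Galilean invariance we assume that $u_1$ has mean zero. The Reynolds number is $R=1/\nu$.

Meshalkin and Sinai [17] proved that the laminar solution $(\sin y,0)$ is unstable on long tori when $R>\sqrt2$. Near this threshold, Nepomniashchii [19] and Sivashinsky [23] formally derived for the $y$-average $V$ of $u_2$ the Cahn–Hilliard equation
$$V_t=\partial_x^2\Big(-\big(\tfrac R2-\tfrac1R\big)V+\tfrac{2\sqrt2}3V^3-\tfrac3{\sqrt2}V_{xx}\Big).\tag{1.2}$$
It suggests that the fluid forms jets $V\approx\pm V_*$ separated by thin layers, called kinks and antikinks, which obey the dynamics of [13, 14]. The resulting scenario of metastability and successive pairings goes back to She [22]; see also [15]. Lucas and Kerswell [16] observed it in direct simulations of (1.1).

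Slow motion is well understood for gradient flows. We recall [6, 7, 10] for the Allen–Cahn equation, [3, 5, 11, 21] for the Cahn–Hilliard equation and its vector version, [20] for an abstract framework, and [9] for damped hyperbolic equations. These results do not transfer to (1.1). No gradient structure is known for it, and the error in (1.2) is a power of $R-\sqrt2$, whereas the force between layers is exponentially small in $L$.

The rigorous results on this regime of (1.1) concern linear instability [8, 17], the bifurcation of steady states [24], and non-decaying solutions in a strip [2]. The closest work is that of Afendikov, Fiedler and Liebscher [1], who described the small bounded steady solutions, including fronts and pulses. To our knowledge, neither the persistence nor the annihilation of layers has been proved for (1.1). The present paper proves both, and follows the cascade to its end.

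### 1.2. Presentation of the main result

For $R-\sqrt2>0$ small, (1.1) has a steady *kink* on the infinite strip (see [1] and Section 2.2). Its mean profile $V$ is odd and tends to $\pm V_*$ at the rate $e^{-\gamma|x|}$, where
$$V_*^2\sim\tfrac{3\sqrt2}4(R-\sqrt2),\qquad \gamma^2\sim\tfrac{2\sqrt2}3(R-\sqrt2).$$
The *antikink* is its image under $y\mapsto\pi-y$. Given an even number of points $h=(h_j)$ on $\mathbb R/L\mathbb Z$, let $u^h$ be obtained by placing kinks and antikinks alternately at the $h_j$. They are joined at the midpoints, with a fixed cutoff applied to the variables $(V,\varphi)$ of Section 2.1.

A *pattern* $\xi$ consists of an even number of points of $\mathbb R/\mathbb Z$, with alternating signs on the intervals between them. We write $\mathrm{sg}_\xi$ for its sign function. Suppose that $\xi$ has at least four points and a unique shortest interval, labelled $(\xi_1,\xi_2)$, of length $\lambda$. Put $\lambda_-=\xi_1-\xi_0$ and $\lambda_+=\xi_3-\xi_2$. The *elimination step* deletes $\xi_1,\xi_2$ and makes the replacement
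$$\xi_0\mapsto\xi_0+\frac{\lambda\lambda_+}{\lambda_-+\lambda_+},\qquad \xi_3\mapsto\xi_3-\frac{\lambda\lambda_-}{\lambda_-+\lambda_+}.\tag{1.3}$$
A pattern with $N$ points is *generic* if this step can be iterated until two points remain. Almost every pattern is generic, since each step is a submersion. We denote the successive patterns by $\xi=\xi^0,\dots,\xi^K$, where $K=N/2-1$. The eliminated lengths are $\lambda_1<\dots<\lambda_K$, and $\lambda_0=0$. Finally, $\|\cdot\|_{\rm ul}$ is the supremum of the $L^2$ norms over the strips $x_0<x<x_0+1$.

**Theorem 1.1.** *For every even $N\ge2$ there is $R_N>\sqrt2$ such that, for each $R\in(\sqrt2,R_N)$, there is $\eta>0$ with the following property. Let $\xi$ be a generic pattern with $N$ points and let $\delta>0$. If $L$ is large enough and $\|u(0)-u^{L\xi}\|_{H^1}\le\eta$, then the solution of (1.1) satisfies:*

*(i) For $0\le k<K$ and $e^{\gamma(\lambda_k+\delta)L}\le t\le e^{\gamma(\lambda_{k+1}-\delta)L}$, there are $N-2k$ points $h(t)$ with*
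$$|h(t)/L-\xi^k|\le\delta,\qquad \|u(t)-u^{h(t)}\|_{\rm ul}\le\delta.$$

*(ii) For all $t\ge e^{\gamma(\lambda_K+\delta)L}$, the same holds with a translate of $\xi^K$. Moreover, $u(t)$ converges in $L^2$ to a steady solution as $t\to\infty$.*

**Remark 1.2.** Both $R$ and $\eta$ stay fixed as $L\to\infty$. The exponent $\gamma$ is the exact decay rate of the Navier–Stokes kink, and the rule (1.3) is exact. Our $R_N$ depends on $N$, and we do not treat the formation of layers from arbitrary data. Some restriction on $R$ is expected: in the simulations of [16], states with several pairs become stable further from the threshold.

The proof has three parts. First, we measure the distance of the flow from the manifold of exact steady profiles by a scalar *defect* and a remainder. In these variables every error term is proportional to the dissipation, however small the latter is.

Next, we construct a Lyapunov functional. The damped unknowns are controlled by adding a quadratic form to the energy of the layers, as is done in [9] for the hyperbolic Allen–Cahn equation. Near a collapsing jet, the energy is corrected so that the exact Navier–Stokes pulse is a constrained critical point. Adapting a Lagrangian to given steady states is an idea of Zelenyak [25].

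Finally, we compare energy and dissipation, in the spirit of [6, 20, 21]. This gives the lifetimes and enough compactness to derive (1.3).

Section 2 contains the steady solutions and the static estimates. Section 3 gives the equations of motion and the persistence of layers. Section 4 treats the collapse and completes the proof.

## 2. Preliminaries

Throughout, $N$ is fixed, $\nu_0=1/\sqrt2$, and $\|\cdot\|$ is the $L^2$ norm. Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$, and the required smallness of $R-\sqrt2$, depend only on $N$. The length of the torus is taken large last. In exponentially small remainders, the rate may depend on the pattern.

### 2.1. The manifold of steady profiles

Let $\langle\cdot\rangle$ be the average in $y$, let $\Pi f=f-\langle f\rangle$, and let $\{f,g\}=f_xg_y-f_yg_x$. Write $u=(-\varphi_y,V+\varphi_x)$ with $V=V(x,t)$ and $\langle\varphi\rangle=0$. Then (1.1) becomes
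$$V_t=j_x,\qquad \Delta\varphi_t=\mathcal F,\tag{2.1}$$
where
$$j=\nu V_x+\langle\varphi_x\varphi_y\rangle,\qquad \mathcal F=\nu\Delta^2\varphi-V\Delta\varphi_y+V_{xx}\varphi_y-\Pi\{\varphi,\Delta\varphi\}-\nu\cos y.$$
The system is invariant under the two maps sending $(V,\varphi)$ to
$$\big(V(-x),-\varphi(-x,y+\pi)\big),\qquad \big(-V(x),-\varphi(x,\pi-y)\big).\tag{2.2}$$
Every constant $V$ gives a steady solution, with $\varphi_V=\nu(\nu\cos y+V\sin y)/(\nu^2+V^2)$.

Define $A$ by $V=(1-\partial_x^2)^2A$, and put $a=(a_0,a_1,a_2)=(A,A_x,A_{xx})$. Linearize at $(0,\cos y)$ and $\nu=\nu_0$, using the variables $D=A_{xxx}$ and $\chi=\varphi-\cos y-\nu_0^{-1}(A+A_{xx})\sin y$. Direct computation gives the linear parts
$$\begin{aligned}j_0&=-\nu_0(3-\partial_x^2)D-\langle\chi_x\sin y\rangle,\\ \mathcal F_0&=\nu_0\Delta^2\chi-\Pi\big(\sin y\,(\Delta+1)\chi_x\big)+\nu_0\cos2y\,(1+\partial_x^2)D.\end{aligned}\tag{2.3}$$

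The next lemma uses Arnold's quadratic form [4], with one weight changed.

**Lemma 2.1.** *Let $k\ne0$, and let $e^{ikx}\sum\omega_ne^{iny}$ be the vorticity of a solution of the linearized equation. Put $q_0=1+k^{-2}$, and $q_n=1-(k^2+n^2)^{-1}$ for $n\neq0$. Then*
$$\frac d{dt}\sum q_n|\omega_n|^2\le-2\nu_0\big(1-(1+k^2)^{-3/2}\big)\sum(k^2+n^2)q_n|\omega_n|^2.$$

*Proof.* With $b_n=1-(k^2+n^2)^{-1}$, the equation is
$$\dot\omega_n=-\nu_0(k^2+n^2)\omega_n-\tfrac k2(b_{n-1}\omega_{n-1}-b_{n+1}\omega_{n+1}).$$
The coupling conserves $\sum b_n|\omega_n|^2$, and $q_0-b_0=2k^{-2}$. Its contribution is therefore at most
$$\frac{2b_1}{|k|}|\omega_0||\omega_1-\omega_{-1}|\le\frac{2\nu_0}{(1+k^2)^{3/2}}\sum_{|n|\le1}(k^2+n^2)q_n|\omega_n|^2.\qquad\square$$

The following reduction is a version of the one in [1], in the coordinates that we need.

**Proposition 2.2.** *Near $(a,\nu)=(0,\nu_0)$ there are maps $G(a,\nu)\in\mathbb R$ and $\Gamma(a,\nu)\in H^5(\mathbb R/2\pi\mathbb Z)$, of any prescribed finite smoothness, such that every small solution of $A_{xxx}=G(a)$ gives a solution $\varphi=\Gamma(a)$ of $j=\mathcal F=0$. At $(0,\nu_0)$, the derivative of $\Gamma$ is $a\mapsto\nu_0^{-1}(a_0+a_2)\sin y$. Moreover, $G=a_1\hat g(a_0,a_1^2/2,a_2)$, where $\hat g$ is even in $(a_0,a_2)$ and*
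$$\hat g(a_0,0,0)=\frac{\nu-1/(2\nu)}{3\nu_0}+\frac43a_0^2+O\big((\nu-\nu_0)^2+a_0^4\big).\tag{2.4}$$

*Proof.* We use the center manifold theorem [12, Chapter 2]. It applies to a smooth semilinear equation in a Hilbert space whose linear part has compact resolvent, of norm $O(1/|k|)$ at $ik$ for large real $k$. It gives a finitely smooth, parameter-dependent, locally invariant manifold in the domain of the linear part. This manifold is tangent to the center space, contains all small bounded solutions, and inherits symmetries and reversibility.

Regard $j=\mathcal F=0$ as an evolution in $x$ for
$$(A,\dots,\partial_x^4A,\ \varphi-\cos y,\ \varphi_x,\varphi_{xx},\varphi_{xxx})\in\mathbb R^5\times H^4\times H^3\times H^2\times H^1.$$
Here $V_{xx}$ is eliminated by differentiating $j=0$. The bi-Laplacian satisfies the resolvent bound, as one sees on each Fourier mode in $y$. All other terms are bounded polynomial maps of the phase space.

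Lemma 2.1 excludes eigenvalues $ik\ne0$. Generalized null vectors correspond to solutions of $j_0=\mathcal F_0=0$ which are polynomial in $x$. Their top coefficients in (2.3) show that $D=\chi=0$. Thus the center space is parametrized by $a$, and $\Gamma$ has the stated derivative.

By (2.2), $G$ is odd in $a$ and odd in $a_1$. Whitney's theorem on even functions gives $\hat g$ on a full neighborhood of the origin.

The constant solutions lie on the manifold, so $\Gamma(a_0,0,0)=\varphi_{a_0}$. Put $g_0=\hat g(a_0,0,0)$, and differentiate the identity $j=0$ in $a_1$ at $(a_0,0,0)$:
$$\nu(1-g_0)^2-\frac{\nu^3}{2(\nu^2+a_0^2)^2}+g_0\langle\partial_{a_2}\Gamma\,\Gamma_y\rangle=0.$$
The last average is $-\nu_0$ at $(0,\nu_0)$. Since $g_0$ is even in $a_0$, (2.4) follows. $\square$

### 2.2. Kinks and pulses

Introduce the scaled variables
$$\varepsilon^2=\tfrac{\sqrt2}3\big(\tfrac R2-\tfrac1R\big),\quad X=\varepsilon x,\quad T=3\nu_0\varepsilon^4t,\quad\Lambda=\varepsilon L,\quad A=V_*v,$$
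where $V_*=\frac32\varepsilon+O(\varepsilon^3)$ is fixed below. Then $A_{xxx}-G(a)=V_*\varepsilon^3d[v]$, where the *defect* is
$$d[v]=v'''-v'g(v,v'^2/2,v'').$$
By Proposition 2.2, $g=3v^2-1+O(\varepsilon^2)$ in $C^{10}$ on bounded sets, and
$$|g-3v^2+1|\lesssim\varepsilon^2(1+v'^2+|v''|)\quad\text{if }|v|\le M,\ \ v'^2+|v''|\le\varepsilon^{-2}.\tag{2.5}$$
Here $M=M(N)$ is large. All functions $v$ in this section satisfy the two conditions in (2.5). Section 3.1 verifies them for solutions.

Suppose that $p$ solves
$$p''(z)=g(z,p(z),p'(z)),\qquad|z|\le M.\tag{2.6}$$
Then every solution of $v''=p'(v)$, $v'^2=2p(v)$ has zero defect. Equation (2.6) is a regular perturbation of $p''=3z^2-1$. By the implicit function theorem, it has an even solution $F$ with two double zeros. We choose $V_*$ so that they are $\pm1$. Thus
$$F=\tfrac14(1-z^2)^2+O(\varepsilon^2),\qquad\kappa^2:=F''(1)=2+O(\varepsilon^2).$$
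The kink is the odd solution of $U'=\sqrt{2F(U)}$, and $\gamma=\varepsilon\kappa$.

For a bounded triple $(v,v',v'')$, solve (2.6) with $p(v)=v'^2/2$ and $p'(v)=v''$, and put $I(v,v',v'')=p'(0)$. This is an odd first integral of $d=0$, and it vanishes on kinks. Along any function $v$,
$$I'=\rho\,d[v],\qquad\text{where }\rho=\partial I/\partial v''=1+O(\varepsilon^2)\text{ is even}.\tag{2.7}$$

For small $\sigma>0$, let $p_\sigma$ be the solution of (2.6) with a double zero at $1-\sigma$. Put
$$K_\sigma(z)=p_\sigma(z)-F(z)+F(1-\sigma)+F'(1-\sigma)(z-1+\sigma).$$
Subtracting the equations gives $K_\sigma=O(\varepsilon^2\sigma)$ and $\partial_\sigma K_\sigma=O(\varepsilon^2)$ in $C^8$. In particular, $p_\sigma'(0)\asymp\sigma$ and $p_\sigma(-1)\asymp-\sigma$.

The corresponding *pulse* $P_\sigma$ is even, has two zeros, and tends to $1-\sigma$ at the rate $\kappa+O(\sigma)$. Its minimum exceeds $-1$ by an amount comparable to $\sqrt\sigma$. Between the zeros, $P_\sigma+1$ and its derivatives are $O(e^{-\rm dist})$, where dist is the distance to the zeros.

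Fix a smooth nonincreasing $\theta$ with $\theta(z)+\theta(-z)=1$ and $\theta=0$ on $[\frac12,\infty)$. The *width* of the pulse is $m(\sigma)=\int\theta(P_\sigma)\,dX$.

**Lemma 2.3.** *Uniformly in $\varepsilon$, as $\sigma\to0$,*
$$m(\sigma)=\kappa^{-1}\log(1/\sigma)+O(1),\qquad\sigma m'(\sigma)\to-1/\kappa.$$

*Proof.* We have $m=2\int\theta\,dz/\sqrt{2p_\sigma}$. Near $-1$, the Morse lemma gives a coordinate $y$ in which $2p_\sigma=y^2-c^2$, with $c^2\asymp\sigma$ and $\sigma\partial_\sigma c/c\to\frac12$. Up to a smooth function of $\sigma$,
$$m=2\int_0^\infty f(c\cosh s,\sigma)\,ds,$$
where $f$ is smooth and compactly supported, and $f(0,\sigma)=\kappa^{-1}+O(\sigma)$. This gives the first claim. Differentiation gives $\sigma m'\to\int_0^\infty f_y(y,0)\,dy=-1/\kappa$. $\square$

Hence $m$ has an inverse $s(\ell)$ for $\ell\ge\ell_0$, with $s\asymp e^{-\kappa\ell}$ and $|s'|\lesssim s$. The constant $\ell_0$ will be large and independent of $\varepsilon$.

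### 2.3. Energy and defect

On $\mathbb R/\Lambda\mathbb Z$, define
$$\mathcal E_0[v]=\int\big(\tfrac12v'^2+F(v)\big)dX,\qquad\mu_0=-v''+F'(v),\qquad S=\int_{-1}^1\sqrt{2F}.$$
We choose $M$ so that $\mathcal E_0\le(N+2)S$ implies $|v|\le M-1$. For $n\le N$ points $h$, with $n$ even, let $U_h$ be the periodization of $\sum\pm(U-\mathrm{sgn})(X-h_j)$ added to the alternating step function with jumps at $h$.

The first lemma is classical (compare [6, 11]).

**Lemma 2.4.** *If $v$ vanishes at $h_1,\dots,h_n$, then*
$$\mathcal E_0[v]\ge nS-C\sum_je^{-\kappa(h_{j+1}-h_j)}.$$
*If the gaps tend to infinity and $\mathcal E_0[v]\le nS+o(1)$, then $\big\||v|-|U_h|\big\|_\infty\to0$, uniformly in $\varepsilon$.*

*Proof.* Consider half of a gap, of length $l$, and let $b$ be the minimum of $F(v)$ on it. If $b=0$, its energy is at least $S/2$. Otherwise use $\frac12v'^2+F\ge\sqrt{2(F-b)}\,|v'|+b$. The energy is then at least
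$$\tfrac12S-b\big((2\kappa)^{-1}\log(1/b)+C-l\big)\ge\tfrac12S-Ce^{-2\kappa l}.$$
Under the second assumption, each half gap has energy $S/2+o(1)$. Local limits at the zeros therefore satisfy $|v'|=\sqrt{2F(v)}$ and $|v|=|U|$. No energy remains elsewhere. $\square$

**Lemma 2.5.** *Given $c,\eta>0$, there is $d_0>0$ such that the following holds for small $\varepsilon$, depending on $c$ and $\eta$. If $\mathcal E_0[v]\le(n+2)S-c$ and $\|d[v]\|\le d_0$, then $v$ has at most $n$ zeros $h$. Their gaps exceed $1/\eta$, and $\|v-U_h\|_{C^2}\le\eta$ for the appropriate signs.*

*Proof.* By (2.5) and interpolation, bounded energy implies
$$\|v'\|_{H^2}\lesssim1+\|d[v]\|.\tag{2.8}$$
Let $\varepsilon,d_0\to0$. Translates of $v$ converge in $C^2_{\rm loc}$, along subsequences, to finite-energy solutions of $v'''=(3v^2-1)v'$. These are $\pm1$ and the translates of $\pm\tanh(X/\sqrt2)$. This gives the closeness and the gaps. The number of zeros is even, and Lemma 2.4 bounds it. $\square$

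Put $\|w\|_h=\|w'\|_{H^2}+\sum|w(h_j)|$, and let dist be the distance to $h$. Then $|w|\lesssim(1+\mathrm{dist})^{1/2}\|w\|_h$.

**Lemma 2.6.** *Let $\eta$ and $\varepsilon$ be small. Suppose that the gaps of $h$ exceed $1/\eta$, that $v$ and $W$ are within $\eta$ of $U_h$ in $C^2$, and that*
$$|W'|+|W''|+|W'''|\lesssim e^{-\rm dist}+\omega,\qquad\|\omega(1+\mathrm{dist})^{1/2}\|\le\eta.$$
*Then $w=v-W$ satisfies*
$$\|w\|_h\lesssim\|d[v]-d[W]\|+\sum|w(h_j)|.$$
*If $U_h<0$ on $(h_1,h_2)$, the term $|w(h_2)|$ may be replaced by $|\int(\theta(v)-\theta(W))|$. The integral is taken between the midpoints of the two adjacent gaps.*

*Proof.* The difference satisfies
$$w'''-(3v^2-1)w'=d[v]-d[W]+3W'(v+W)w+O(\varepsilon^2)\big(|w'|+|W'|(|w|+|w''|)\big).$$
If the claim fails, let $\eta,\varepsilon\to0$ and normalize $\|w\|_h=1$, with the right side of the claimed estimate tending to zero.

Near each $h_j$, a subsequence converges in $C^2_{\rm loc}$ to a solution of $w''-(3U^2-1)w=\text{const}$ which grows at most like $|X|^{1/2}$. Testing with $U'$ shows that the constant is zero. Hence the limit is a multiple of $U'$. The constraints force this multiple to vanish, in the second version because $\int\theta'(U)U'\ne0$.

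It follows that $\|W'w\|+\|(v^2-1)w'\|\to0$. Thus $\|w'''-2w'\|\to0$ and $\|w\|_h\to0$, a contradiction. $\square$

We record two elementary facts about smooth functions $\Phi[v]$ of $(v,v',v'',v''')$.

First, suppose that $\Phi$ is affine in $v'''$, has coefficients $O(\varepsilon^2)$ in $C^2$, and vanishes on constants. In the setting of Lemma 2.6, the weighted bounds give
$$\|\Phi[v]-\Phi[W]\|\lesssim\varepsilon^2\|w\|_h.\tag{2.9}$$
Second, if $\Phi[1]=0$ and $|f|_3=|f|+\dots+|f'''|$, then for bounded arguments
$$\big|\Phi[1+f_1+f_2]-\Phi[1+f_1]-\Phi[1+f_2]\big|\lesssim|f_1|_3|f_2|_3.\tag{2.10}$$
The same holds at $-1$.

Both facts apply to
$$e_0[v]:=\mu_0'+d[v]=v'\big(F''(v)-g(v,v'^2/2,v'')\big),$$
which also vanishes on kinks.

**Proposition 2.7.** *Let $c,\lambda>0$. Suppose that $\mathcal E_0[v]\le(n+2)S-c$ and that $v$ has $n\ge2$ zeros with gaps at least $\lambda\Lambda$. Put $\vartheta=\Lambda^2e^{-\kappa\lambda\Lambda}$ and $d=d[v]$. Then, with constants and the smallness of $\varepsilon$ depending also on $c$,*
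$$\|e_0[v]\|\le C\varepsilon^2\|d\|+\vartheta,\qquad|\mathcal E_0[v]-nS|\le C\Lambda^2\|d\|^2+\vartheta.$$

*Proof.* If $\|d\|\ge d_0$, then (2.5) and (2.8) give $\|e_0\|\lesssim\varepsilon^2(1+\|d\|)$, and both claims follow.

Otherwise apply Lemmas 2.5 and 2.6 with $W=U_h$. By (2.10) on each gap, the quantities $d[W]$, $e_0[W]$, $\mu_0[W]$ and $W(h_j)$ are $O(e^{-\kappa\lambda\Lambda})$. Likewise $\mathcal E_0[W]=nS+O(\Lambda e^{-\kappa\lambda\Lambda})$. Hence
$$\|v-U_h\|_h\lesssim\|d\|+\Lambda^{1/2}e^{-\kappa\lambda\Lambda}.$$
Now use (2.9), Taylor's formula for $\mathcal E_0$, and $\|w\|_{H^1}\lesssim\Lambda\|w\|_h$. $\square$

### 2.4. The energy near a short interval

The error $\vartheta$ is too large to follow a collapse, so we correct the energy. Let $\xi$ have $n\ge4$ points and a unique shortest interval $(\xi_1,\xi_2)$, of length $\lambda$. By (2.2) we may assume that its sign is negative. Let $\lambda'>\lambda$ be the next smallest length.

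For $0\le\beta\le1$, define $\xi(\beta)$ by moving $\xi_0,\xi_1$ to the right by $\beta\lambda\lambda_+/(\lambda_-+\lambda_+)$, and $\xi_2,\xi_3$ to the left by $\beta\lambda\lambda_-/(\lambda_-+\lambda_+)$. At $\beta=1$ the points $\xi_1,\xi_2$ meet, and we recover (1.3).

Choose a smooth cutoff $\zeta$, a function of $X/\Lambda$, which equals $1$ near $[\xi_1,\xi_2]$ and is supported in $(\xi_0(1),\xi_3(1))$. Put
$$\ell[v]=\int\zeta\,\theta(v)\,dX.$$
Let $\delta$ be much smaller than $\lambda$, $\lambda'-\lambda$ and the margins of $\zeta$. The *channel* $\mathcal T$ consists of the functions $v$ with $\mathcal E_0[v]\le(n+1)S$ and $\ell[v]\ge\ell_0$ that have zeros $h$ satisfying
$$\|v-U_h\|_\infty\le\tfrac1{10},\qquad|h/\Lambda-\xi(\beta)|\le\delta\ \text{ for some }\beta\in[0,1].$$
In the channel, $\ell[v]=h_2-h_1+O(1)$. We write $\sigma=s(\ell[v])$.

The functions $K_\sigma$ and $p_\sigma$ both have a double zero at $1-\sigma$. Hence $\alpha_\sigma=-(1-\theta)K_\sigma/p_\sigma$ is smooth, with $\alpha_\sigma=O(\varepsilon^2\sigma)$ and $\partial_\sigma\alpha_\sigma=O(\varepsilon^2)$. Define
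$$\mathcal C(\sigma,v)=\int\zeta\Big(\tfrac12\alpha_\sigma(v)v'^2+\theta(v)\big(K_\sigma(v)-K_\sigma(-1)\big)\Big)dX.$$
When $v$ is a pulse, the integral is taken over $\mathbb R$ with $\zeta=1$. Define $B$ by $B(\infty)=0$ and
$$B'(\ell)=K_s(-1)-s'(\ell)\,(\partial_\sigma\mathcal C)(s,P_s),\qquad s=s(\ell).$$
Then $|B|\lesssim\varepsilon^2s$. The *corrected energy* is
$$\mathcal E[v]=\mathcal E_0[v]+\mathcal C(\sigma,v)+B(\ell[v]).$$
On $\mathcal T$ we have $|\mathcal E-\mathcal E_0|\lesssim\varepsilon^2\sigma\sqrt\ell\lesssim\varepsilon^2$.

The $L^2$ gradient of $\mathcal E$ is $\mu=\mu_0+\mu_1+\Theta\,\zeta\theta'(v)$, where
$$\mu_1=-(\zeta\alpha_\sigma(v)v')'+\tfrac12\zeta\alpha_\sigma'(v)v'^2+\zeta(\theta K_\sigma)'(v),$$
$$\Theta=s'(\ell)\big(\partial_\sigma\mathcal C(\sigma,v)-\partial_\sigma\mathcal C(\sigma,P_\sigma)\big).$$
On the pulse, with $\zeta=1$, we have $\mu_1=-(\alpha_\sigma p_\sigma)'+(\theta K_\sigma)'=K_\sigma'$. Therefore
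$$\mu_0+\mu_1=F'(1-\sigma)\quad\text{is constant on }P_\sigma.\tag{2.11}$$

**Proposition 2.8.** *For $v\in\mathcal T$ and $d=d[v]$,*
$$\|\mu'+d\|\lesssim\varepsilon^2\|d\|,\qquad\sigma\lesssim\Lambda^{1/2}\|d\|,\tag{2.12}$$
$$-C\Lambda^{1/2}\|d\|\le\mathcal E[v]-nS\le C\big(\Lambda^{1/2}\|d\|+\Lambda^2\|d\|^2\big).\tag{2.13}$$
*There is $d_0>0$ such that, if $\|d\|\le d_0$, then $\ell[v]>\ell_0+1$ and*
$$\Big|\int_{h_0}^{h_3}d\,\Big|+\sum_{j\ne0,2}\Big|\int_{h_j}^{h_{j+1}}d\,\Big|\lesssim\|d\|,\qquad\int_{h_0}^{h_1}d\ge-C\|d\|.\tag{2.14}$$

*Proof.* Choose $d_0$ by Lemma 2.5, with $c=S$ and $\eta$ small in terms of $\ell_0$ and Lemma 2.6. If $\|d\|\ge d_0$, then (2.8) gives $\|\mu'+d\|\lesssim\varepsilon^2(1+\|d\|)$, and (2.12)–(2.13) follow. From now on, assume $\|d\|\le d_0$.

*Step 1: a reference profile.* Let $P$ be the translate of $P_\sigma$ whose left zero is $h_1$, and let $\tilde h=h\setminus\{h_1,h_2\}$. Let $\varsigma$ be a cutoff which equals $1$ around the pulse and falls to $0$ across the middle third of each adjacent gap. Put
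$$W=U_{\tilde h}+(P-1+\sigma)-\sigma\varsigma,\qquad w=v-W,$$
with the second term periodized. Let $\Lambda_1$ be the shorter of the two adjacent gaps.

Since $m(\sigma)=\ell[v]$ and $\theta$ is symmetric, the right zero of $P$ tends to $h_2$ as $\eta\to0$. Thus Lemma 2.6 applies, with $\omega$ coming from $\sigma\varsigma'$.

We have $\sigma\gtrsim e^{-\kappa(\lambda+3\delta)\Lambda}$, while all other gaps exceed $(\lambda'-2\delta)\Lambda$. It follows that
$$e^{-(\kappa-C\sigma)(\lambda'-2\delta)\Lambda}\le\sigma e^{-c\Lambda}.$$
This is seen by distinguishing whether $\sigma$ is below a small fixed number. So every product of tails in (2.10) is $O(\sigma e^{-c\Lambda})$. The same bound holds for $w(h_j)$, $j\ne2$, and for the integral constraint of Lemma 2.6. The only larger residual comes from $\sigma\varsigma'$. Using also (2.11), we obtain
$$\|d[W]\|\lesssim\sigma\Lambda_1^{-1/2},\qquad\|(\mu_0+\mu_1)'[W]+d[W]\|\lesssim\varepsilon^2\sigma\Lambda_1^{-1/2},\tag{2.15}$$
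where $\sigma$ is held fixed in $\mu_1$. Lemma 2.6 gives $\|w\|_h\lesssim\|d\|+\sigma\Lambda_1^{-1/2}$.

*Step 2: the first integral.* Up to $O(\|w\|_h+\sigma e^{-c\Lambda})$, the value of $I$ along $v$ is $p_\sigma'(0)\asymp\sigma$ at $h_1,h_2$, and it is $0$ at the other zeros. Integrating (2.7) over the shorter adjacent gap gives $\sigma\lesssim\Lambda_1^{1/2}\|d\|+\|w\|_h$. Consequently
$$\sigma\Lambda_1^{-1/2}+\|w\|_h\lesssim\|d\|.\tag{2.16}$$
Since $\rho$ is even and the energy is bounded, $\|\rho-\rho(1,0,0)\|\lesssim1$. Integrating (2.7) between zeros now proves (2.14).

*Step 3: the gradient.* By (2.9), (2.15) and (2.16), we have $\|(\mu_0+\mu_1)'+d\|\lesssim\varepsilon^2\|d\|$. Here we used that $v,W\ge\frac12$ where $\zeta'\ne0$, so that $\mu_1'$ vanishes on the relevant constants.

In $\partial_\sigma\mathcal C$, the kinetic term is quadratic in $v'$, and the potential term is supported within a bounded distance of $[h_1,h_2]$. Hence
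$$|\Theta|\lesssim\varepsilon^2\sigma\big(\ell^{3/2}\|w\|_h+\sigma^2\Lambda_1^{-1}+e^{-c\Lambda}\big)\lesssim\varepsilon^2\|d\|,$$
because $\sigma\ell^{3/2}\lesssim1$. This proves (2.12).

*Step 4: the energy.* In the same way, $|\mathcal E-\mathcal E_0|\lesssim\sigma(1+\ell^{3/2}\|w\|_h)\lesssim\sigma+\|d\|$. Lemmas 2.3 and 2.4 give $\mathcal E_0\ge nS-C\sigma$, which yields the lower bound in (2.13).

For the upper bound, write
$$\tfrac12P'^2+F(P)=\sqrt{2F(P)}\,|P'|+\tfrac12\big(|P'|-\sqrt{2F(P)}\big)^2.$$
The first term integrates to at most $2S$. The second is $O((p_\sigma-F)^2/F)$, which is $O(\sigma^2)$ where $P\ge-\frac12$. Where $P\le-\frac12$, put $y=P+1\ge y_0\asymp\sqrt\sigma$. The integral there is bounded by a multiple of
$$\sigma^2\int_{y_0}^\infty\frac{dy}{y^2\sqrt{y^2-y_0^2}}\lesssim\sigma.$$
With (2.10), this gives $\mathcal E_0[W]\le nS+C(\sigma+\Lambda\sigma^2)$. Since $\|\mu_0[W]\|\lesssim\sigma\Lambda^{1/2}$ and $\|w\|_{H^1}\lesssim\Lambda\|d\|$, Taylor's formula and (2.16) finish the proof. $\square$

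## 3. Dynamics near the steady profiles

### 3.1. Equations for the motion

Solutions of (1.1) with $H^1$ data are global, continuous in $H^1$, and smooth for $t>0$. In the original variables, define
$$D=A_{xxx}-G(a),\qquad\chi=\varphi-\Gamma(a),\qquad\mathcal N=\|D\|_{H^3}+\|\chi\|_{H^3},$$
$$\varrho=|\nu-\nu_0|+\|A\|_\infty+\|A_x\|_{H^4}+\|\chi\|_{H^2}.$$
The superscripts lo and hi denote the parts with $x$-frequencies $|k|\le k_0$ and $|k|>k_0$.

**Proposition 3.1.** *There are $k_0,\varrho_0,c>0$ and a quadratic form $Q\asymp\|D^{\rm hi}\|_{H^2}^2+\|\chi\|_{H^2}^2$, with constants independent of $L\ge1$, such that, while $\varrho\le\varrho_0$,*
$$A_t=3\nu_0\,\partial_x(-D+r),\qquad\|r\|\lesssim\mathcal N,\qquad\frac{dQ}{dt}+\|r\|^2+c\,\mathcal N^2\le\tfrac18\|D\|^2.$$

*Proof.* Substitute $A_{xxx}=G(a)+D$ and $\varphi=\Gamma(a)+\chi$ in $j$ and $\mathcal F$. The results are polynomials in $D,\dots,D_{xxx}$ and the derivatives of $\chi$, with coefficients depending smoothly on $(a,\nu)$. Their constant terms vanish, because a steady solution passes through every $a$. At $(0,\nu_0)$ their linear parts are (2.3).

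The functions $D,D_x$ are $O(\varrho)$ in $L^\infty$, and $\nabla\chi$ is $O(\varrho)$ in $L^4\cap L^\infty_xL^2_y$. Each monomial contains at most one factor $D_{xx}$ or $D_{xxx}$. Also, $\{\chi,\Delta\chi\}$ is the divergence of $\Delta\chi\,(-\chi_y,\chi_x)$. Therefore
$$\|j-j_0\|_{H^1}+\|\mathcal F-\mathcal F_0\|_{H^{-1}}\lesssim\varrho\mathcal N.$$
Now $A_t=(1-\partial_x^2)^{-2}j_x$, so $\|a_t\|_{H^2}\lesssim\mathcal N$. Differentiating the definitions of $D$ and $\chi$ gives
$$\begin{aligned}D_t&=\partial_x^4(1-\partial_x^2)^{-2}j_0+f_1,\\ \Delta\chi_t&=\mathcal F_0-\nu_0^{-1}\Delta\big(\sin y\,(1+\partial_x^2)(1-\partial_x^2)^{-2}\partial_xj_0\big)+f_2,\end{aligned}$$
with $\|f_1\|_{H^1}+\|f_2\|_{H^{-1}}\lesssim\varrho\mathcal N$.

For small $k_0$, pairing the second equation with $\Delta\chi^{\rm lo}$ gives
$$\frac d{dt}\|\Delta\chi^{\rm lo}\|^2\le-c\|\chi^{\rm lo}\|_{H^3}^2+C\|D\|^2+C\varrho\mathcal N^2.$$

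For $|k|>k_0$, the change of variables preceding (2.3) is invertible. It turns the linear part of the system into the linearized vorticity equation. Lemma 2.1 therefore gives a form $Q^{\rm hi}\asymp\|D^{\rm hi}\|_{H^2}^2+\|\chi^{\rm hi}\|_{H^2}^2$ with
$$\frac{dQ^{\rm hi}}{dt}\le-c(k_0)\big(\|D^{\rm hi}\|_{H^3}^2+\|\chi^{\rm hi}\|_{H^3}^2\big)+C(k_0)\varrho\mathcal N^2.$$

By (2.3), the function $r=D+(3\nu_0)^{-1}(1-\partial_x^2)^{-2}j$ satisfies
$$\|r\|\lesssim k_0^2\|D\|+k_0\|\chi^{\rm lo}\|+\|D^{\rm hi}\|+\|\chi^{\rm hi}\|_{H^1}+\varrho\mathcal N.$$
Take $Q=c'\|\Delta\chi^{\rm lo}\|^2+C'Q^{\rm hi}$. Choose, in this order, $c'$ small, $k_0$ small, $C'$ large and $\varrho_0$ small. $\square$

In scaled variables, put
$$\mathcal Q=\frac{3\nu_0Q}{\varepsilon V_*^2},\qquad\mathcal D=\frac{c\,\mathcal N^2}{\varepsilon^5V_*^2},$$
and rescale $r$ like $D$. Writing a dot for $\partial_T$, we have
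$$\dot v=J',\qquad J=-d+r,\qquad\|d\|^2+\|J\|^2+\mathcal Q\lesssim\mathcal D.\tag{3.1}$$

The smallness of $\varrho$ is propagated by the bound $\mathcal E_0+\mathcal Q\le(N+2)S$. Indeed, this bound gives $\|A\|_\infty\lesssim\varepsilon$ and $\|A_x\|+Q^{1/2}\lesssim\varepsilon^{3/2}$. Since $\|G(a)\|_{H^2}\lesssim\varrho\|A_x\|_{H^4}$, it follows that $\|A_x\|_{H^4}\lesssim\varepsilon^{3/2}$. So $\varrho\lesssim\varepsilon$, and the conditions in (2.5) hold. All the estimates below preserve this energy bound, and continuity in time closes the argument.

Let $\mathcal H[v]$ be a functional whose gradient $\mu$ satisfies $\|\mu'+d\|\le\frac15\|d\|+\vartheta$. Young's inequality gives
$$\dot{\mathcal H}=-\int\mu'J\le-\tfrac14\|d\|^2+\|r\|^2+\tfrac32\|\mu'+d\|^2.$$
Adding Proposition 3.1, we obtain the basic inequality
$$\frac d{dT}(\mathcal H+\mathcal Q)\le-\mathcal D+3\vartheta^2.\tag{3.2}$$

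We also need the structure of the flux on long scales:
$$J=-c_*d+f_3'+f_4,\qquad c_*>0,\qquad\|f_3\|+\|f_4\|_{L^1}\le C(\varepsilon)\mathcal D^{1/2}.\tag{3.3}$$
To see this, write the polynomial $j$ as
$$j=c_0(a)D+c_1(a)D_x+\nu D_{xx}+\langle\chi_x\Gamma_y+\Gamma_x\chi_y+\chi_x\chi_y\rangle+O(D^2).$$
Write $c_1D_x$ and $\langle\chi_x\Gamma_y\rangle$ as derivatives plus terms containing $a_x$, which is bounded in $L^2$. The distance of $a$ from $(\pm V_*,0,0)$ is also bounded in $L^2$. By (2.2), $c_0$ takes the same value at these two points, namely $-3\nu_0+O(\varepsilon)$. Finally, $(1-\partial_x^2)^{-2}j-j$ is the derivative of a function of norm $O(\mathcal N)$. This proves (3.3).

### 3.2. Persistence of the layers

We now argue along an arbitrary sequence of solutions with $\Lambda\to\infty$ and $\varepsilon$ fixed. Write $\bar v(T,z)=v(T,\Lambda z)$ for $z\in\mathbb R/\mathbb Z$.

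Sequences of bounded energy are relatively compact in $L^2(\mathbb R/\mathbb Z)$. Their limits take the values $\pm1$ and have at most $\liminf\mathcal E_0/S$ jumps [18]. Moreover, (3.1) gives
$$\|\bar v(T_2)-\bar v(T_1)\|_{H^{-1}}\lesssim\Lambda^{-3/2}\int_{T_1}^{T_2}\mathcal D^{1/2}\,dT.\tag{3.4}$$

**Proposition 3.2.** *Let $c>0$, and let $\varepsilon$ be small depending on $N$ and $c$. Let $\xi$ have $n\le N$ points and shortest length $\lambda$. Suppose that, at a time $T_0$,*
$$\mathcal E_0+\mathcal Q\le(n+2)S-c,\qquad\bar v\to\mathrm{sg}_\xi\ \text{ in }L^1.$$
*Fix $\delta\in(0,\lambda)$ and put $\vartheta=e^{-\kappa(\lambda-\delta)\Lambda}$. Then, uniformly for $\Lambda^4\le T-T_0\le\vartheta^{-1}$,*
$$\bar v(T)\to\mathrm{sg}_\xi\ \text{ in }L^1,\qquad\mathcal E_0+\mathcal Q\le nS+3\vartheta.$$
*If $n=2$, this holds for all $T\ge T_0+\Lambda^4$, up to a translation of $\xi$ depending on $T$.*

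*Proof.* While $\bar v$ stays in a small fixed neighborhood of $\mathrm{sg}_\xi$, the function $v$ has $n$ zeros with gaps at least $(\lambda-\delta/2)\Lambda$. Put $Y=\mathcal E_0+\mathcal Q-nS$. Lemma 2.4, Proposition 2.7 (with $c/2$) and (3.2) give
$$\dot Y\le-\mathcal D+\vartheta^2,\qquad-\vartheta\le Y\le C\Lambda^2\mathcal D+\vartheta.$$
Hence the energy assumption persists with $c/2$, and
$$Y\le Ce^{-(T-T_0)/(C\Lambda^2)}+2\vartheta.$$
Apply the Cauchy–Schwarz inequality on consecutive time intervals of length $\Lambda^2$. This gives $\int\mathcal D^{1/2}\lesssim\Lambda$ up to time $T_0+\Lambda^4$. On the remaining interval, $\int\mathcal D\lesssim\vartheta$, and so $\int\mathcal D^{1/2}\lesssim1$. By (3.4) and compactness, $\bar v$ changes by $o(1)$ in $L^1$ and cannot leave the neighborhood.

If $n=2$, use a neighborhood of the set of translates of $\mathrm{sg}_\xi$. Every limit has at most two jumps, and $\int\bar v$ is conserved. Thus the solution stays in this neighborhood for all time. $\square$

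## 4. Reduced dynamics of the layers

### 4.1. Collapse of the shortest interval

**Proposition 4.1.** *There is $c_1=c_1(N)>0$ with the following property. Let $\xi$, $n$, $\lambda$ and $\delta$ be as in Section 2.4. Suppose that, at time $T_0$,*
$$\bar v\to\mathrm{sg}_\xi\ \text{ in }L^1,\qquad\mathcal E_0+\mathcal Q\le nS+e^{-\kappa\lambda\Lambda/2}.$$
*Then there is a time $T_1\le T_0+e^{\kappa(\lambda+4\delta)\Lambda}$ at which*
$$\bar v\to\mathrm{sg}_{\xi(1)}\ \text{ in }L^1,\qquad\mathcal E_0+\mathcal Q\le nS-c_1.$$

*Proof.* By Lemma 2.4, $v(T_0)\in\mathcal T$. Let $T_1$ be the exit time from $\mathcal T$, and put $Y=\mathcal E+\mathcal Q-nS$. Then $Y(T_0)\lesssim e^{-\kappa\lambda\Lambda/2}$.

*Step 1: duration.* On $[T_0,T_1]$, Proposition 2.8 and (3.2) give $\dot Y\le-\mathcal D$ and
$$\sigma\lesssim(\Lambda\mathcal D)^{1/2},\qquad-C(\Lambda\mathcal D)^{1/2}\le Y\le C\big((\Lambda\mathcal D)^{1/2}+\Lambda^2\mathcal D\big).\tag{4.1}$$
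Also $|Y|\lesssim1$ and $\sigma\gtrsim\sigma_*:=e^{-\kappa(\lambda+3\delta)\Lambda}$. Thus
$$\mathcal D\gtrsim\sigma_*^2/\Lambda+\min\{Y^2/\Lambda,\ |Y|/\Lambda^2\}.$$
Using $Y$ as the variable of integration,
$$T_1-T_0\le\int\frac{|dY|}{\mathcal D}\lesssim\frac\Lambda{\sigma_*}+\Lambda^3,\qquad\int_{T_0}^{T_1}\mathcal D^{1/2}\,dT\le\int\frac{|dY|}{\mathcal D^{1/2}}\lesssim\Lambda^{3/2}.\tag{4.2}$$
We have $\mathcal E_0\le nS+C\varepsilon^2$. If $\ell_0$ is large, Lemma 2.4 and continuity give $\|v-U_h\|_\infty\le\frac1{20}$. So the solution can leave $\mathcal T$ only through $\ell=\ell_0$ or through the condition on the positions. We exclude the second possibility.

*Step 2: the law of motion.* Fix $\delta_1\ll\delta^2$. Let $T_2$ be the first time at which $\ell=\delta_1\Lambda$, or $T_1$ if that comes earlier. Introduce
$$\tau=\Lambda^{-3/2}\int_{T_0}^T\mathcal D^{1/2},\qquad\bar J=(\Lambda/\mathcal D)^{1/2}J,\qquad\bar d=(\Lambda/\mathcal D)^{1/2}d.$$
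Then $\partial_\tau\bar v=\partial_z\bar J$, and $\bar J,\bar d$ are bounded in $L^2(dz)$. The range of $\tau$ is bounded by (4.2).

Along a subsequence, $\bar v$ converges in $L^2$, uniformly in $\tau$, to the sign function of a continuous family of patterns $(z_j(\tau))$ with $n$ points. Also $\bar J$ and $\bar d$ converge weakly. We keep the same names for the limits. By (3.3), they satisfy $\bar J=-c_*\bar d$.

Let $\mathcal M$ be the primitive with $\partial_z\mathcal M=\bar v$ and $\partial_\tau\mathcal M=\bar J$. On $(z_j,z_{j+1})$ it has the form $\pm z+b_j(\tau)$, and there $\bar J=db_j/d\tau$.

The times with $\|d\|>d_0$ have $\tau$-measure $O(\Lambda^{-3/2})$, because $\int\mathcal D\,dT\lesssim1$. At all other times (2.14) applies, and its errors become $O(\Lambda^{-1/2})$ after rescaling. In the limit,
$$\frac{db_j}{d\tau}=0\quad(j\ne0,2),\qquad(z_1-z_0)\frac{db_0}{d\tau}+(z_3-z_2)\frac{db_2}{d\tau}=0,\qquad\frac{db_0}{d\tau}\le0.$$
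The points $z_j$ are the corners of the continuous graph of $\mathcal M$. Hence only $z_0,\dots,z_3$ move, and the intervals $(z_0,z_1)$ and $(z_2,z_3)$ keep their lengths $\lambda_-$ and $\lambda_+$. They move towards each other, with displacements in the ratio $\lambda_+:\lambda_-$.

Thus the limit is $\xi(\beta(\tau))$ with $\beta$ nondecreasing. For large $\Lambda$ it follows that $T_2<T_1$, and that $h(T_2)/\Lambda$ is within $O(\delta_1)$ of $\xi(1)$.

*Step 3: the end of the collapse.* Integration by parts gives $|\dot\ell|\lesssim\mathcal D^{1/2}$. By (4.1), while $\ell$ descends from $l+1$ to $l$, the integral of $\mathcal D$ is at least a multiple of $\Lambda^{-1/2}e^{-\kappa l}$. Apply this with $l$ equal to the smallest value of $\ell$ reached so far. On $[T_2,T_1]$ we obtain $Y<0$, and $b=\log(1/|Y|)$ is decreasing, with
$$-C\le b\le\kappa\min\{\ell,\delta_1\Lambda\}+C\log\Lambda.$$
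The lower bound on $Y$ in (4.1) gives $\mathcal D^{1/2}\lesssim\Lambda^{1/2}|\dot b|$. Therefore
$$\int_{T_2}^{T_1}\mathcal D^{1/2}\,dT\lesssim\delta_1\Lambda^{3/2},\qquad\int_{T_2}^{T_1}(\mathcal D/\ell)^{1/2}\,dT\lesssim\delta_1^{1/2}\Lambda.\tag{4.3}$$
By (3.4) and compactness, the first bound keeps $\bar v$ as close as we wish to $\mathrm{sg}_{\xi(1)}$ when $\delta_1$ is small. This controls $\ell/\Lambda$ and the zeros other than $h_1,h_2$.

It remains to show that the small pulse does not drift. Let $\psi$ be smooth, odd and supported in $[-2,2]$, with $\psi(y)=y$ on $[-1,1]$. Define $H(T)$, near the midpoint of the pulse, by
$$\int\psi\Big(\frac{X-H}\ell\Big)(1-v)\,dX=0.$$
On the support of the integrand, $1-v$ equals $2\cdot\mathbf 1_{(h_1,h_2)}$ up to an error bounded in $L^2$. Hence, within $\ell/4$ of the midpoint, the $H$-derivative of the integral is $-2+O(\ell^{-1/2})$. There is a unique root there, at distance $O(\ell^{1/2})$ from the midpoint.

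At this root, the $\ell$-derivative of the integral is $O(\ell^{-1/2})$, and the contribution of $\dot v=J'$ is $O(\ell^{-1/2}\|J\|)$. Thus $|\dot H|\lesssim(\mathcal D/\ell)^{1/2}$. By (4.3), the pulse moves by $O(\delta_1^{1/2}\Lambda)$.

The condition on the positions therefore holds strictly, and $\ell(T_1)=\ell_0$. Since $\delta_1$ is arbitrary, $\bar v(T_1)\to\mathrm{sg}_{\xi(1)}$.

*Step 4: loss of energy.* While $\ell\in[\ell_0,\ell_0+1]$, Proposition 2.8 gives $\|d\|\ge d_0$. During the last crossing of this interval,
$$\int\mathcal D\gtrsim d_0\int\mathcal D^{1/2}\gtrsim d_0.$$
Thus $Y(T_1)\le-2c_1$, with $c_1$ independent of $\varepsilon$ and $\xi$. We conclude from $|\mathcal E-\mathcal E_0|\lesssim\varepsilon^2$. $\square$

### 4.2. The last pair

**Proposition 4.2.** *Under the assumptions of Proposition 3.2 with $n=2$, and for large $\Lambda$, the solution converges in $L^2$ to a steady state as $T\to\infty$.*

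*Proof.* We first construct the steady state. By the inverse function theorem, (2.6) has a solution $p$ near $F$ with prescribed small negative minima $-m_\pm$ near $\pm1$. Let $Z$ be the corresponding periodic solution of $Z''=p'(Z)$, $Z'^2=2p(Z)$.

Take $\log(1/m_\pm)$ comparable to $\Lambda$. As in Lemma 2.3, the positive and negative phases of $Z$ have lengths $\kappa^{-1}\log(1/m_\pm)+O(1)$. The integral of $Z$ over a period is their difference, up to $O(1)$. By Brouwer's theorem we can choose $m_\pm$ so that $Z$ has period $\Lambda$ and $\int Z=\int v$. Then $p-F=O(e^{-c\Lambda})$.

Let $\mathcal E_p$ and $e_p$ be defined like $\mathcal E_0$ and $e_0$, with $p$ in place of $F$. We claim that, for $T\ge T_0+\Lambda^4$,
$$\|e_p[v]\|\lesssim\varepsilon^2\|d\|,\qquad|\mathcal E_p[v]-\mathcal E_p[Z]|\lesssim\Lambda^3\|d\|^2.\tag{4.4}$$
If $\|d\|\ge e^{-c'\Lambda}$ with $c'$ small, this follows from Proposition 2.7.

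Otherwise $v$ is exponentially close to $U_h$. Translate $Z$ so that it crosses zero at $h_1$ in the same direction as $v$. Let $W(X)=Z(X-z\psi(X))$, where $\psi$ is $0$ near $h_1$, is $1$ near $h_2$, and varies only in the middle thirds of the two gaps. Choose $z$ so that $W(h_2)=0$. Equality of the integrals gives $z=O(1)$.

Since $d[Z]=e_p[Z]=0$, we have $\|d[W]\|+\|e_p[W]\|\lesssim|z|e^{-c\Lambda}$. Lemma 2.6 and the equality of the integrals then give
$$\|v-W\|_h\lesssim\|d\|+|z|e^{-c\Lambda},\qquad|z|\lesssim\Lambda^{3/2}\|v-W\|_h.$$
Hence $\|v-W\|_h\lesssim\|d\|$ and $\|v-Z\|_{H^1}\lesssim\Lambda^{3/2}\|d\|$. Now (4.4) follows from (2.9) and the fact that $Z$ is a critical point of $\mathcal E_p$.

Put $Y=\mathcal E_p[v]-\mathcal E_p[Z]+\mathcal Q$. By (3.2) and (4.4),
$$\dot Y\le-\mathcal D\le-|Y|/(C\Lambda^3).$$
Since $Y$ is bounded, it is nonnegative and decays exponentially. Thus $\int^\infty\mathcal D^{1/2}<\infty$, and $v$ converges in $H^{-1}$. Because $A$ is bounded in $H^5$, it converges in $H^4$.

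Along a sequence of times $\mathcal D\to0$, so the limit is a translate of $Z$. Consequently $\mathcal Q\to0$ and $\chi\to0$ in $H^2$. By Proposition 2.2, the limiting flow is steady. $\square$

### 4.3. Proof of the main result

*Proof of Theorem 1.1.* Choose $R_N$ so that the preceding results hold for all even $n\le N$, with $c=S$ and with $c=c_1$. It suffices to argue along an arbitrary sequence of admissible solutions with $L\to\infty$.

For the datum $u^{L\xi}$, we have $\varrho\lesssim\varepsilon$ and $\mathcal E_0+\mathcal Q=NS+o(1)$. A perturbation of size $\eta$ in $H^1$ changes $A$ by $O(\eta)$ in $H^5$ and $\varphi$ by $O(\eta)$ in $H^2$. Thus, for $\eta$ small independently of $L$, the assumptions of Proposition 3.2 hold at $T_0=0$, with $n=N$ and $c=S$.

If $N\ge4$, Proposition 4.1 applies from time $\Lambda^4$. Its conclusion is the assumption of Proposition 3.2 for $\xi^1$, with $n=N-2$ and $c=c_1$. We iterate, using a tolerance much smaller than $\delta$ in both propositions.

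Recall that $\kappa\Lambda=\gamma L$ and that $T$ is a fixed multiple of $t$. On the $k$-th time range in the theorem we therefore have, uniformly,
$$\bar v\to\mathrm{sg}_{\xi^k},\qquad\mathcal E_0+\mathcal Q\le(N-2k)S+o(1).$$
When $k=K$, the first limit holds up to translation.

By Lemma 2.4, $\mathcal Q\to0$ and $\|v-U_h\|_\infty\to0$, for zeros $h$ with $h/\Lambda\to\xi^k$. The uniform bound on $A_x$ in $H^4$ upgrades this convergence to $C^4$. Since $V=(1-\partial_x^2)^2A$ and $\varphi=\Gamma(a)+\chi$, with $\chi\to0$ in $H^2$, we obtain $\|u-u^{h/\varepsilon}\|_{\rm ul}\to0$. Proposition 4.2 gives the convergence to a steady state. $\square$
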